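\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\md}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Self-Similar Dirichlet Forms on All Connected Sierpi\'nski Sponges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct analytically a self-similar strongly local regular Dirichlet form with sub-Gaussian heat kernel estimates on every connected Sierpi\'nski sponge, in every dimension and without any symmetry. Self-similarity holds for suitable weights on an iterate of the defining maps. The walk dimension can be any number larger than $2\theta$, where $\theta$ is the growth exponent of shortest chains of cells, and no number smaller than $2\theta$ is possible. On the standard carpet, the walk dimensions that occur are exactly the numbers larger than $2$.
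\end{abstract}

\section{Introduction}

To obtain the Sierpi\'nski carpet (SC), one cuts the unit square along a $3\times3$ grid, discards the middle box and repeats. The same recipe can be run with any grid in any dimension and with any choice of retained boxes. We call the result a \emph{Sierpi\'nski sponge}. Examples are SC, the Menger sponge, the Vicsek set, the right-angled Sierpi\'nski gasket and the self-affine sets of Bedford and McMullen. A connected sponge need not have any symmetry, and it can be infinitely ramified while also having cut points.

A basic question is whether such a set carries a local regular Dirichlet form satisfying a self-similarity identity
$$\calE(u,u)=\sum_w\rho_w\calE(u\circ f_w,u\circ f_w).$$
On SC, the diffusion was constructed by Barlow and Bass \cite{BB89} and the self-similar form by Kusuoka and Zhou \cite{KZ92}. Barlow and Bass \cite{BB99} then treated generalized carpets in higher dimensions. These works use probability. Grigor'yan and Yang \cite{GY19} found an analytic construction on SC from non-local forms. They described the energy as a supremum of graph energies, up to constants, and deduced heat kernel estimates.

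Analytic constructions for further families are due to Cao and Qiu \cite{CQ24}, Kigami \cite{Kig23}, and Cao, Qiu and Wang \cite{CQW26}. Very recently, Murugan \cite{Mur26} covered all generalized carpets. These are the connected sponges which have all the symmetries of the cube, contain its edges and satisfy a non-diagonality condition. For finitely ramified sets, symmetry is known to be unnecessary. Peirone \cite{Pei14} proved that a self-similar energy exists if both the generating maps and the weights may be chosen, and he showed in \cite{Pei19} that choosing the weights alone is not always enough.

Our main result removes every assumption on the sponge except connectedness. We obtain a self-similar form, its description by graph energies and sub-Gaussian heat kernel estimates, which are the conclusions of \cite[Theorems 2.5 and 2.8]{GY19}. We can also prescribe the walk dimension, in a range which is optimal up to its endpoint. On SC, where \cite{GY19} gives one form with one walk dimension, we obtain a self-similar form for every $\beta>2$.

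Here is what we do not claim. Our weights $\rho_w$ are attached to the words of a large length $k$. They are not all equal, and neither are the weights of the reference measure. In particular, the forms on SC are not the Brownian form. We do not decide the endpoint for a general sponge, and we do not treat self-similar sets which are not built on a grid.

The construction has four steps. First, we find a tree in $K$ which meets the neighbouring copies of $K$ only in a totally disconnected set. Second, we put large weights along this tree, except on finitely many arcs, called gates, which carry adjustable weights. Almost all other weights are very small. Third, Brouwer's theorem gives simultaneously the gate weights and a finite network which reproduces itself under renormalization. The resistance constant and the cutoff constant of this network satisfy inequalities of the type $x\le C+x/2$. So they are bounded independently of the size of the network. This replaces all arguments based on symmetry. Finally, we pass to the limit.

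Several ideas come from earlier work. Fixed point arguments for networks go back to Lindstr\o m \cite{Lin90}, and weights were used as free parameters in \cite{HMT06,Pei14}. Our cutoff inequality is a variant of that of Barlow and Bass \cite{BB04}. We average over layers as Andres and Barlow do \cite{AB15}, and we split a function between the two plates of a condenser as Eriksson-Bique does \cite{EB26}. Matching weights on opposite faces is the usual way to make a self-similar measure doubling \cite{Yun07}. The passage from weak monotonicity to a self-similar form follows \cite{KZ92,GY19}. The heat kernel estimates use the main theorem of \cite{EB26}.

\section{Statement of the Main Results}

Fix integers $d\ge1$ and $b_1,\ldots,b_d\ge2$, and a set $D\subseteq\prod_i\{0,\ldots,b_i-1\}$ with at least two elements. Let $A=\mathrm{diag}(b_1,\ldots,b_d)$ and $f_a(x)=A^{-1}(x+a)$. The sponge is the non-empty compact set $K\subseteq[0,1]^d$ with $K=\bigcup_{a\in D}f_a(K)$. \emph{We always assume that $K$ is connected.} Put
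$$b=\min_ib_i,\qquad |x|=\max_i|x_i|^{\log b/\log b_i}.$$
Distances refer to the metric $|x-y|$, in which every $f_a$ is a similarity of ratio $1/b$. If the $b_i$ are equal, then $|\cdot|$ is the maximum norm.

For $w\in W_n:=D^n$, let $f_w=f_{w_1}\circ\cdots\circ f_{w_n}$ and
$$K_w=f_w(K)=A^{-n}(K+z_w),\qquad z_w\in\Z^d.$$
We identify $w$ with the \emph{cell} $K_w$ of level $n$. We also use $Y=K+\Z^d$. Its cells of level $n$ are the sets $K_w+z$ with $z\in\Z^d$, and the \emph{position} of such a cell is $z_w+A^nz$. Two cells of the same level \emph{touch} if they intersect. A cell touches at most $3^d$ cells. There is $c_0\in(0,1]$ such that cells of level $n$ which do not touch are at distance at least $c_0b^{-n}$.

Touching makes $W_n$ a connected graph. Let $\Delta_n$ be its diameter. Replacing each cell of a path by a path of subcells gives $\Delta_{n+m}+1\le(\Delta_n+1)(\Delta_m+1)$. Hence the limit
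$$\theta=\lim_{n\to\infty}\frac{\log(\Delta_n+1)}{n\log b}\in[1,\infty)$$
exists. If the metric on $K$ is bi-Lipschitz equivalent to a geodesic metric, as it is for SC and the Menger sponge, then $\theta=1$.

\begin{lem}\label{lem_port}
There is a finite set $P\subseteq K$ such that $P\subseteq\bigcup_{a\in D}f_a(P)$, and such that $P\cap(P+z)\ne\emptyset$ whenever $z\in\Z^d$ and $K\cap(K+z)\ne\emptyset$.
\end{lem}

We call $f_w(P)+z$ the set of \emph{ports} of $K_w+z$. Thus touching cells have a common port. Given $k\ge1$ and positive weights $(\rho_w)_{w\in W_k}$, define $\rho_w$ for $w\in W_{km}$ as the product over its $m$ blocks of length $k$. Let
$$V_m=\bigcup_{w\in W_{km}}f_w(P),\qquad a_m(u)=\sum_{w\in W_{km}}\rho_w\sum_{p,q\in f_w(P)}(u(p)-u(q))^2.$$
The sets $V_m$ increase to a dense subset $V_*$ of $K$.

\begin{thm}\label{thm_form}
Let $\beta>2\theta$. For every sufficiently large $k$ there are positive weights $(\rho_w)_{w\in W_k}$ with sum $b^{k\beta}$ for which the following holds. The self-similar probability measure $\mu$ with weights $b^{-k\beta}\rho_w$ is doubling, and there is a strongly local regular Dirichlet form $(\calE,\calF)$ on $L^2(K;\mu)$ with these properties.
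\begin{enumerate}
\item For all $u\in\calF$ and $w\in W_k$, we have $u\circ f_w\in\calF$, and
$$\calE(u,u)=\sum_{w\in W_k}\rho_w\calE(u\circ f_w,u\circ f_w).$$
\item $\calF\cap C(K)=\{u\in C(K):\sup_ma_m(u)<\infty\}$, and on this set $\calE(u,u)\asymp\sup_ma_m(u)$.
\end{enumerate}
\end{thm}

The form is obtained as a limit of the non-local forms $(1-\lambda)\sum_m\lambda^ma_m$, with $\lambda\uparrow1$ along an ultrafilter.

We say that a Dirichlet form on $L^2(K;\mu)$ satisfies $\mathrm{HKE}(\beta)$ if it has a heat kernel such that, for all $t>0$ and almost all $x,y$,
\begin{align*}
p_t(x,y)&\le\frac{C}{\mu(B(x,t^{1/\beta}))}\exp\left(-c\left(\frac{|x-y|}{t^{1/\beta}}\right)^{\frac{\beta}{\beta-1}}\right),\\
p_t(x,y)&\ge\frac{c}{\mu(B(x,t^{1/\beta}))}\qquad\text{if }|x-y|\le ct^{1/\beta}.
\end{align*}
If the metric is bi-Lipschitz equivalent to a geodesic one, chaining turns the second bound into a lower bound of the same shape as the first; see \cite[proof of Theorem 6.5]{GT12}.

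\begin{thm}\label{thm_hk}
The form of Theorem \ref{thm_form} satisfies $\mathrm{HKE}(\beta)$.
\end{thm}

The threshold $2\theta$ cannot be lowered, even if self-similarity is given up. This is a consequence of results of Murugan and Cheeger.

\begin{thm}\label{thm_sharp}
Suppose that $\mu$ is a doubling measure on $K$ and that a strongly local regular Dirichlet form on $L^2(K;\mu)$ satisfies $\mathrm{HKE}(\beta)$ for some $\beta>1$. Then $\beta\ge2\theta$. If $K$ is SC, then $\beta>2$.
\end{thm}

\begin{cor}
SC carries a doubling self-similar measure and a self-similar strongly local regular Dirichlet form satisfying $\mathrm{HKE}(\beta)$, with respect to some iterate of its eight maps, if and only if $\beta>2$.
\end{cor}

\begin{rmk}
The value $2\theta$ is attained on the cube $[0,1]^d$ with equal $b_i$, but not on SC. The passage to an iterate cannot be dropped. Indeed, for $[0,1]$ generated by two maps of ratio $1/2$, the only doubling self-similar measure is Lebesgue measure, and it allows only $\beta=2$ by \cite{GHL03}.
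\end{rmk}

Section \ref{sec_tree} contains the geometry, and Section \ref{sec_weight} defines a family of weights. Section \ref{sec_fixed} selects the weights and proves the key estimates. Section \ref{sec_mono} derives weak monotonicity and produces continuous functions of finite energy. The three theorems are proved in Sections \ref{sec_form}, \ref{sec_hk} and \ref{sec_sharp}.

NOTATION. We write $C,c$ for positive constants whose values can vary, and $f\asymp g$ for $cg\le f\le Cg$. For a quadratic form, $E(u)$ means $E(u,u)$. We fix $p_0\in P$ and put $x_w=f_w(p_0)$. For a function $\vphi$ on a subset of $Y$, we put $\vphi_z=\vphi(\cdot+z)$.

\section{One Good Tree}\label{sec_tree}

Let
$$\calN=\{v\in\Z^d\setminus\{0\}:K\cap(K+v)\ne\emptyset\},\qquad \partial K=\bigcup_{v\in\calN}K\cap(K+v).$$
Then $\calN\subseteq\{-1,0,1\}^d$, and $\calN\neq\emptyset$ because $K$ is connected.

\begin{proof}[Proof of Lemma \ref{lem_port}]
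For $v\in\calN$, choose $a(v),a'(v)\in D$ such that $f_{a(v)}(K)$ meets $f_{a'(v)}(K)+v$. Then $v^+:=Av+a'(v)-a(v)\in\calN$. By the contraction principle, there are $p_v,q_v\in K$ with
$$p_v=f_{a(v)}(p_{v^+}),\qquad q_v=f_{a'(v)}(q_{v^+})\qquad(v\in\calN).$$
We have $p_v-q_v-v=A^{-1}(p_{v^+}-q_{v^+}-v^+)$ for all $v$, which forces $p_v=q_v+v$. Take $P=\{p_v,q_v:v\in\calN\}$.
\end{proof}

The next lemma rests on the observation that an arc shared by two copies of $K$ has a subarc with nearby parallel copies in $K$.

\begin{lem}\label{lem_arc}
Any two distinct points of $K$ are joined by an injective path $\gamma:[0,1]\to K$ such that $\gamma^{-1}(\partial K)$ is nowhere dense.
\end{lem}

\begin{proof}
By Hata's theorem \cite{Hat85}, a connected attractor of contractions is locally connected. So $K$ is arcwise connected, and sufficiently close points are joined by arcs of small diameter. The injective paths with the given endpoints form a non-empty $G_\delta$ subset of the complete space of all paths with these endpoints. Hence they form a Baire space. For $v\in\calN$ and an open interval $J\subseteq(0,1)$ with rational ends, the condition $\gamma(J)\not\subseteq K+v$ is open. It suffices to show that it is dense.

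Suppose that $\gamma(J)\subseteq K+v$. After shrinking $J$, the diameter of $\gamma(J)$ is as small as we like, and each coordinate $\gamma_i$ is either constant on $J$ or constant on no subinterval. Call $i$ \emph{fixed} if $\gamma_i$ is constant on $J$ with value in $\Z[1/b_i]$. Every $i$ with $v_i\ne0$ is fixed. Choose $m_0$ with $b_i^{m_0}\gamma_i\in\Z$ for all fixed $i$. By Baire's theorem, there is a dense set of $t\in J$ such that $\gamma_i(t)\notin\Z[1/b_i]$ for all other $i$.

For such $t$, take decreasing sequences of cells $C_m$ of $K$ and $C_m'$ of $K+v$, of level $m$, which contain $\gamma(t)$. Write $C_m'=C_m+A^{-m}e$ with $e\in\{-1,0,1\}^d$. If $i$ is not fixed, then $e_i=0$. If $i$ is fixed, then for $m\ge m_0$ each of the two sequences of grid boxes stays on one side of the hyperplane $x_i=\gamma_i$. Thus $e=e(t)$ does not depend on $m\ge m_0$, and $e_i=v_i$ whenever $v_i\ne0$. Moreover, $\gamma(t)-A^{-m}e\in C_m\subseteq K$.

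One value of $e$ occurs on a dense subset of some interval $[s_0,s_1]\subseteq J$. Since $K$ is closed,
$$\Gamma_m:=\gamma([s_0,s_1])-A^{-m}e\subseteq K\qquad(m\ge m_0).$$
This arc misses $K+v$, as one sees from a coordinate with $v_i\ne0$. For large $m$ it therefore misses all of $\gamma$. Join $\gamma(s_0)$ and $\gamma(s_1)$ to their translates by small arcs $\alpha_0$ and $\alpha_1$. Put $s=(s_0+s_1)/2$. For large $m$ these arcs are disjoint, $\alpha_0$ meets $\gamma$ only at times in $J\cap[0,s)$, and $\alpha_1$ meets it only at times in $J\cap(s,1]$.

Consequently $\alpha_0\cup\Gamma_m\cup\alpha_1$ contains an arc from some $\gamma(t_0)$ to some $\gamma(t_1)$, with $t_0<s<t_1$ in $J$, which has no other point on $\gamma$. This arc must meet $\Gamma_m$. Substituting it for $\gamma|_{[t_0,t_1]}$ gives the required injective path close to $\gamma$.
\end{proof}

Starting from one point of $P$, add the other points one at a time. Each time use an arc from Lemma \ref{lem_arc}, stopped when it first reaches the set already built. This gives a finite topological tree $T$ with $P\subseteq T\subseteq K$. The set $Z=T\cap\partial K$ is nowhere dense in each edge, so it is compact and totally disconnected. It follows that
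\begin{equation}\label{eqn_chain}
\begin{gathered}
\text{for each }\eta>0\text{ there is }\eta'\in(0,\eta)\text{ such that every finite chain}\\
\text{in }Z+\Z^d\text{ with steps shorter than }\eta'\text{ has diameter at most }\eta.
\end{gathered}
\end{equation}
Otherwise periodicity and compactness would give a non-degenerate continuum in a finite union of translates of $Z$. But a finite union of totally disconnected compact metric spaces is totally disconnected.

Choose finitely many disjoint closed arcs in the interiors of edges of $T$, away from $P\cup Z$. We call them \emph{gates}. The components left after removing their interiors from $T$ are the \emph{pieces} $T_j$. Each gate $I$ meets exactly two pieces, denoted by $T_I^0$ and $T_I^1$.

\begin{prop}\label{prop_tree}
The gates can be chosen so that there are disjoint closed sets $F_0,F_1\subseteq Y$ with the following properties. The set $F_1$ is compact and contains $K$. The set $F_0$ contains every $K+z$ disjoint from $K$. Every translate $T_j+z$ of a piece lies in $F_0$ or in $F_1$.
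\end{prop}

\begin{proof}
Apply (\ref{eqn_chain}) with $\eta=c_0/3$, and divide $Z+\Z^d$ into classes connected by chains with steps shorter than $\eta'$. Let $F_1'$ be the union of $K$ and the classes at distance less than $\eta'$ from $K$. Let $F_0'$ be the union of the other classes and the translates $K+z$ disjoint from $K$. Then $\dist(F_0',F_1')\ge\eta'$.

Choose the gates so that all pieces have diameter less than $\eta'/4$. If $T_j$ meets $\partial K$, then $T_j+z$ meets exactly one of $F_0',F_1'$, and we add it to that set. If not, then $T_j+z$ is disjoint from all $K+z'$ with $z'\ne z$. We then add it to $F_1'$ if $z=0$, and to $F_0'$ if $z\ne0$. The enlarged sets are closed and disjoint.
\end{proof}

Fix $\sigma>0$ such that $20\sigma$ is smaller than each of the following distances: between $F_0$ and $F_1$; between two pieces; between two gates; between a gate and a piece it does not meet; between a gate and $K+z$ with $z\ne0$.

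\section{A Family of Weights}\label{sec_weight}

Fix $\theta'\in(\theta,\beta/2)$. We first fix two integers $k_0,k_1$. Then come a large integer $L$, any sufficiently large $k$, and finally $\delta>0$ with
\begin{equation}\label{eqn_delta}
3^d\delta(\#W_k)^2\le L^{-2}.
\end{equation}
In this section and the next, \emph{constants $C$ do not depend on $L,k,\delta$}, nor on the parameters $\tau,n,\Theta$ introduced later. Cells of level $k$ are called \emph{small}.

Choose $k_1$ with $b^{-k_1}\le\sigma/10$. In each cell of level $k_1$, fix a connected family of at most $\#P(\Delta_{k-k_1}+1)$ small subcells whose ports include the ports of that cell. For a piece $T_j$, take the union of these families over the cells of level $k_1$ meeting $T_j$. This union is connected, and its members are the \emph{piece cells} of $T_j$. The \emph{gate cells} of $I$ are defined in the same way, except that piece cells are omitted. These cells lie in the closed $\sigma/10$-neighbourhood of their piece or gate. The cells of $I$, $T_I^0$ and $T_I^1$ together form a connected family. Let $\Pi\subseteq V_1$ be the set of ports of piece cells. Then $P\subseteq\Pi$.

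Next let $S_0=\{u\in W_{k_0}:K_u\cap T\ne\emptyset\}$ and
$$B_0=\{z_u:u\in S_0,\ K_u\cap\partial K\ne\emptyset\}+A^{k_0}\Z^d.$$
Let $B_j$ be the set of points of $\Z^d$ within $\ell^\infty$-distance $j$ of $B_0$. As $k_0\to\infty$, the set $A^{-k_0}B_2$ lies in arbitrarily small neighbourhoods of $Z+\Z^d$. By (\ref{eqn_chain}), we can fix $k_0$ so that the $\ell^\infty$-connected components of $B_2$ have uniformly bounded diameter.

Let $S\subseteq W_k$ consist of the piece cells, the gate cells and all words $vu$ with $v\in W_{k-k_0}$ and $u\in S_0$. The family $S$ is connected, because $\bigcup_vf_v(T)$ is connected and contains $P$. For $w\in S$, let $\ell(w)$ be the graph distance within $S$ from $w$ to the piece cells.

Let $\approx$ be the equivalence relation on $W_k$ generated by
\begin{equation}\label{eqn_match}
z_w-z_{w'}=A^kv-v\quad\text{for some }v\in\calN.
\end{equation}
Under (\ref{eqn_match}), $K_w$ meets $K_{w'}+v$. So every cell in a class with more than one element meets $\partial K$. In particular, the class of a gate cell is a singleton. Any two equivalent cells satisfy $z_w-z_{w'}=A^kv-v$ with $v\in\{-1,0,1\}^d$, and a class has at most $2^d$ elements. Call a cell \emph{tied} if its class is not a singleton and meets $S$. Call it \emph{free} if it is neither tied, nor a piece cell, nor a gate cell.

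Let $N-1$ be the number of cells which are gate cells or are equivalent to piece cells. Put $M_0=b^{k\beta}/N$. Since $N\le Cb^{k\theta'}$,
\begin{equation}\label{eqn_super}
N/M_0\le Cb^{k(2\theta'-\beta)}\to0\qquad(k\to\infty).
\end{equation}
This is the only use of the assumption $\beta>2\theta$. We take $k$ so large that $M_0\ge2$.

For parameters $\tau_I\in[0,M_0]$, one for each gate, define
$$\bar\rho_w=\begin{cases}M,&w\text{ a piece cell},\\ \delta^{\ell(w)},&w\text{ any other cell of }S,\\ \delta^{\#W_k},&w\notin S,\end{cases}
\qquad
\rho_w=\max_{w'\approx w}\bar\rho_{w'}+\sum_I\tau_I1_{\{w\text{ is a gate cell of }I\}}.$$
Here $M$ is determined by $\sum_w\rho_w=b^{k\beta}$. It is an affine function of $\tau$, and $M\ge M_0$ by the choice of $N$.

\begin{lem}\label{lem_neighbor}
There is $C_*=C_*(k,\delta)$, independent of $\tau$ and $m$, such that $\rho_w\le C_*\rho_{w'}$ whenever $w,w'\in W_{km}$, $z\in\Z^d$ and $K_w$ touches $K_{w'}+z$.
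\end{lem}

\begin{proof}
Let $w_j,w_j'\in W_k$ be the blocks of $w,w'$. Put $v_0=z$ and $v_j=A^kv_{j-1}+z_{w_j'}-z_{w_j}$. Ancestors of touching cells touch, so $v_j\in\calN\cup\{0\}$. A non-zero coordinate of $v_{j-1}$ keeps its sign, hence its value, in $v_j$. Thus $v_j=v_{j-1}$ for all but at most $d$ indices. For such $j$ we have $w_j=w_j'$ or (\ref{eqn_match}), so $\rho_{w_j}=\rho_{w_j'}$. All weights lie in $[\delta^{\#W_k},b^{k\beta}]$, and the claim follows.
\end{proof}

For a quadratic form $E$ on $\R^{V_n}$, define a form on $\R^{V_{n+1}}$ by
$$\Phi E(u)=\sum_{w\in W_k}\rho_wE(u\circ f_w).$$
Note that $a_m=\Phi^ma_0$.

\begin{lem}\label{lem_free}
Suppose that $(u(p)-u(q))^2\le RE(u)$ for all $u\in\R^{V_n}$ and $p,q\in P$. Then for all $f\in\R^{V_{n+1}}$,
$$\sum_{w\text{ free}}\rho_wf(x_w)^2\le\max_\Pi f^2+CR\,\Phi E(f).$$
\end{lem}

\begin{proof}
A free cell $w$ has $\rho_w=\bar\rho_w$. Let $H(w)$ be the set of small cells with the same ancestor of level $k-k_0$ as $w$. It has $N_0=\#W_{k_0}$ elements. Take a shortest path in $H(w)$ from $w$ to $S$, and continue along a shortest path in $S$ to a piece cell. Every cell of the first part has weight at least $\rho_w$. Every later cell has weight at least $\rho_w/\delta$. Consecutive cells have a common port. Hence, by the Cauchy--Schwarz inequality,
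$$\rho_wf(x_w)^2\le3\delta\max_\Pi f^2+3RN_0\sum_{w'\in H(w)}\rho_{w'}E(f\circ f_{w'})+3R\delta\,\#W_k\,\Phi E(f).$$
Sum over $w$ and use (\ref{eqn_delta}).
\end{proof}

The \emph{wall} of a set $U$ of small cells of $Y$ consists of the small cells outside $U$ which touch a cell of $U$.

\begin{lem}\label{lem_wall}
Let $k$ be large in terms of $L$. For every bounded $F\subseteq Y$ there are finite sets $U_1,\ldots,U_L$ of small cells of $Y$ with the following properties.
\begin{enumerate}
\item $U_i$ contains all small cells at distance at most $\sigma/4$ from $F$. The cells of $U_i$ and of its wall lie in the $\sigma$-neighbourhood of $F$.
\item No cell belongs to two of the $L$ walls.
\item If $K_w+z$ belongs to a wall and $w$ is tied, then $K_w+z$ is within distance $\sigma/4$ of a translate of a piece.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\sigma_i=\sigma/4+i\sigma/(2L)$. Start with the small cells at distance at most $\sigma_i$ from $F$. If one of them has its position in a component of $B_2$, add all small cells with position in that component. This defines $U_i$. The cells of its wall have distance from $F$ in $(\sigma_i,\sigma_i+Cb^{-k}]$. This gives (1) and (2).

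No wall cell has its position in $B_1$. Indeed, such a cell and its neighbour in $U_i$ would have positions in the same component of $B_2$, so both would be in $U_i$.

Now let $w$ be tied, and take $w'\in S$ in its class. Then $K_{w'}$ meets $\partial K$. If $w'=vu$ with $u\in S_0$, then $K_u$ also meets $\partial K$. So $z_{w'}\in B_0$, and every translate $K_w+z$ has its position in $B_1$. Otherwise $w'$ is a piece cell, and $K_w$ is within $\sigma/10+b^{-k}$ of a translate of a piece. This proves (3).
\end{proof}

\section{Resistance and Cutoff Estimates}\label{sec_fixed}

A \emph{network} on a finite set is a form $E(u)=\sum_{x\ne y}c(x,y)(u(x)-u(y))^2$, where $c$ is symmetric and non-negative and the sum runs over ordered pairs. Put
$$|E|=\sum_{x\ne y}c(x,y),\qquad\langle u;\vphi\rangle_E=\sum_{x\ne y}c(x,y)u(x)^2(\vphi(x)-\vphi(y))^2.$$
If $0\le\vphi\le1$, the product rule gives
\begin{equation}\label{eqn_product}
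E(u\vphi)\le2E(u)+2\langle u;\vphi\rangle_E,\qquad\langle u;\vphi\rangle_E\le2E(u)+2E(u\vphi).
\end{equation}

\begin{lem}\label{lem_hardy}
Let $\psi$, with $0\le\psi\le1$, minimize a network $E$ among the functions equal to $0$ on $X_0$ and to $1$ on $X_1$. If $f$ vanishes on $X_0$, or if it vanishes on $X_1$, then $\langle f;\psi\rangle_E\le4E(f)$.
\end{lem}

\begin{proof}
Replacing $\psi$ by $1-\psi$ if necessary, we may assume that $f=0$ on $X_1$. Then $f^2\psi$ vanishes on $X_0\cup X_1$, so $E(\psi,f^2\psi)=0$. Write $\nabla$ for the difference along an edge and a bar for the mean over its two ends. Since $\nabla(f^2\psi)=\overline{f^2}\,\nabla\psi+2\bar\psi\bar f\,\nabla f$, we obtain
$$\langle f;\psi\rangle_E=-2\sum c\,\bar\psi\bar f\,\nabla f\,\nabla\psi\le2\langle f;\psi\rangle_E^{1/2}E(f)^{1/2}.\qedhere$$
\end{proof}

Fix $n\ge1$. For a network $G$ on $V_{n+1}$, let $\Tr G(u)$ be the minimum of $G$ over all extensions of $u\in\R^{V_n}$. It is again a network. It depends continuously on $G$, because the extensions can be restricted to take values in $[\min u,\max u]$. Let
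$$Q(u)=\sum_{x\in V_n}(u(x)-u(p_0))^2,\qquad\veps=\frac1{n\,\#V_n}.$$
A \emph{cutoff} on $V_n+\Z^d$ is a function with values in $[0,1]$ which equals $1$ on $V_n$ and vanishes on $V_n+z$ whenever $K\cap(K+z)=\emptyset$. Cutoffs on $V_*+\Z^d$ and on $Y$ are defined in the same way.

\begin{thm}\label{thm_fixed}
For suitable $L$ and all large $k$, the following holds. For every $n\ge1$ there are parameters $\tau$, a network $E$ on $V_n$ and a cutoff $\vphi$ on $V_n+\Z^d$ such that
\begin{equation}\label{eqn_fixed}
E=\veps Q+\Tr\Phi E,\qquad a_0\le CE,\qquad E(\vphi_z)\le C\quad(z\in\Z^d).
\end{equation}
\end{thm}

\begin{proof}
\emph{Step 1: a fixed point.} For a gate $I$ and $i=0,1$, put
\begin{align*}
O_I&=\{w\in W_k:\dist(K_w,I)\le6\sigma\},\\
X_I^i&=\{w\in W_k:\dist(K_w,I)\ge3\sigma,\ \dist(K_w,T_I^i)\le\sigma/4\}.
\end{align*}
No cell of $O_I$ meets $\partial K$, so none is tied. When we speak of the values of a function on a small cell $w$, we mean its values on $f_w(V_n)$. Define the conductance of the gate by
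$$g_I(E,\tau)=\min\Big\{\sum_{w\in O_I}\rho_wE(\psi\circ f_w):\ \psi\in\R^{V_{n+1}},\ \psi=i\text{ on the cells of }X_I^i,\ i=0,1\Big\}.$$
There is a minimizer $\psi_I$ with values in $[0,1]$, and $g_I$ is continuous.

Let $\Theta$ be a large number, specified in Step 4. On the compact convex set of pairs $(E,\tau)$ with $|E|\le\Theta$ and $\tau_I\in[0,M_0]$, consider the continuous map
$$E\mapsto s(\veps Q+\Tr\Phi E),\qquad\tau_I\mapsto\big(0\vee(\tau_I+1-g_I)\big)\wedge M_0,$$
where $s=\min\{1,\Theta/|\veps Q+\Tr\Phi E|\}$. By Brouwer's theorem it has a fixed point, which we use from now on. Put $G=s\Phi E$. Then
\begin{equation}\label{eqn_alt}
E=s\veps Q+\Tr G,\qquad g_I>1\Rightarrow\tau_I=0,\qquad g_I<1\Rightarrow\tau_I=M_0.
\end{equation}
Write $G_w(u)=s\rho_wE(u\circ f_w)$ and $G_I=\sum_{w\in O_I}G_w$.

The form $E$ vanishes only on constants. Let $R\ge1$ be the least number such that
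$$(u(x)-u(y))^2\le RE(u)\qquad(x,y\in\Pi,\ u\in\R^{V_n}),$$
and put $\|u\|^2=u(p_0)^2+RE(u)$. Let $\kappa$ be the least number for which some cutoff $\vphi$ satisfies
\begin{equation}\label{eqn_kappa}
\langle u;\vphi_z\rangle_E\le\kappa\|u\|^2\qquad(z\in\Z^d,\ u\in\R^{V_n}).
\end{equation}
Both numbers are finite, and an optimal $\vphi$ exists by compactness. Taking $u=1$ gives $E(\vphi_z)\le\kappa$. We will prove that $\kappa\le C$, then that $s=1$, and then that $R\le C$.

\medskip
\emph{Step 2: averaged cutoffs.} For a bounded set $F\subseteq Y$, take the sets $U_i$ from Lemma \ref{lem_wall}, and identify cells with their positions. Define
$$[F](x)=\frac1L\sum_{i=1}^L\max_{y\in U_i}\vphi(A^kx-y),\qquad x\in V_{n+1}+\Z^d,$$
where an empty maximum is $0$. This function equals $1$ on the small cells at distance at most $\sigma/4$ from $F$. It vanishes on those not contained in the $\sigma$-neighbourhood of $F$. It is constant on each cell outside the walls, and on a wall cell at most one of the $L$ terms is non-constant. So, if $K_w+z$ is a wall cell, (\ref{eqn_kappa}) gives
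$$\langle f;[F]_z\rangle_{G_w}\le3^d\kappa L^{-2}\big(s\rho_wf(x_w)^2+RG_w(f)\big).$$
By Lemma \ref{lem_free},
\begin{equation}\label{eqn_small}
\sum_{w\in X}\langle f;[F]_z\rangle_{G_w}\le C\kappa L^{-2}\Big(\max_\Pi f^2+RG(f)\Big),
\end{equation}
provided that each $w\in X\subseteq W_k$ for which $K_w+z$ is a wall cell is free or satisfies $f(x_w)=0$.

We use the functions
\begin{gather*}
h=[F_1],\qquad\eta_I=[\{x\in K:\dist(x,I)\le4\sigma\}],\\
\zeta_I^i=[\{x\in K:\dist(x,I)\ge3\sigma,\ \dist(x,T_I^i)\le\sigma/4\}].
\end{gather*}
Lemma \ref{lem_wall} and the choice of $\sigma$ give the following facts.
\begin{enumerate}
\item[(a)] The wall cells $K_w+z$ of $h$ are at distance more than $\sigma/4$ from all translates of pieces. So such a $w$ is free or is a gate cell.
\item[(b)] $\eta_I$ equals $1$ on the gate cells of $I$ and vanishes on all small cells of $Y$ outside $O_I$. Each of its wall cells is free or belongs to $X_I^0\cup X_I^1$.
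\item[(c)] $\zeta_I^i$ equals $1$ on $X_I^i$ and $0$ on $X_I^{1-i}$. Each of its wall cells in $O_I$ is free or is a piece cell of $T_I^i$.
\end{enumerate}
The function $[T_I^1]$ is admissible in the definition of $g_I$. If $\tau_I=0$, its wall cells in $O_I$ have weight at most $\delta$. In that case $g_I\le3^d\delta\,\#W_k\,\kappa$. With (\ref{eqn_delta}) and (\ref{eqn_alt}), we obtain in all cases
\begin{equation}\label{eqn_gate}
g_I\le1+\kappa L^{-2}.
\end{equation}

\medskip
\emph{Step 3: the bound on $\kappa$.} We build a competitor $\vphi'$ for (\ref{eqn_kappa}). For each $z$ and $I$, define $e_0,e_1\in\{0,1\}$ by $T_I^i+z\subseteq F_{e_i}$. Put $\psi_{I,z}=e_0(1-\psi_I)+e_1\psi_I$, and define on $V_{n+1}$
$$\vphi'_z=h_z+\sum_I\eta_I(\psi_{I,z}-h_z).$$
The $\eta_I$ have disjoint supports and vanish on $\partial K$. So these formulas define a single function $\vphi'$ on $V_{n+1}+\Z^d$ with values in $[0,1]$. By Proposition \ref{prop_tree}, it is a cutoff. Note that $\psi_{I,z}=h_z$ on the cells of $X_I^0\cup X_I^1$.

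Let $u\in\R^{V_n}$. Extend it to $V_{n+1}$ so that $E(u)=s\veps Q(u)+G(u)$. With $t=\max_\Pi|u|$, we have $t^2+RG(u)\le3\|u\|^2$. The product rule, applied on each small cell, gives
$$\langle u;\vphi'_z\rangle_G\le3\sum_{w\text{ not a gate cell}}\langle u;h_z\rangle_{G_w}+3\sum_I\sum_{w\notin X_I^0\cup X_I^1}\langle u;\eta_I\rangle_{G_w}+3\sum_I\langle u;\psi_I\rangle_{G_I}.$$
By (a), (b) and (\ref{eqn_small}), the first two terms are at most $C\kappa L^{-2}\|u\|^2$.

For the last term, put $f=(|u|-t)^+$. Then $f=0$ on $\Pi$, $G(f)\le G(u)$, and
$$\langle u;\psi_I\rangle_{G_I}\le2t^2g_I+2\langle f;\psi_I\rangle_{G_I}.$$
Write $\zeta=\zeta_I^0$. The function $\zeta f$ vanishes on $X_I^1$, and $(1-\zeta)f$ vanishes on $X_I^0$. Lemma \ref{lem_hardy}, (\ref{eqn_product}), (c) and (\ref{eqn_small}) now give
\begin{align*}
\langle f;\psi_I\rangle_{G_I}&\le8G_I(\zeta f)+8G_I((1-\zeta)f)\\
&\le32G(f)+32\langle f;\zeta\rangle_{G_I}\le C(1+\kappa L^{-2})\|u\|^2.
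\end{align*}
Together with (\ref{eqn_gate}), this proves $\langle u;\vphi_z'\rangle_G\le C(1+\kappa L^{-2})\|u\|^2$.

We also have $\veps Q(u\vphi'_z)\le2\veps Q(u)+2u(p_0)^2$. Hence, by (\ref{eqn_product}),
\begin{align*}
\langle u;\vphi_z'\rangle_E&\le2E(u)+2s\veps Q(u\vphi_z')+2G(u\vphi_z')\\
&\le6E(u)+4u(p_0)^2+4\langle u;\vphi_z'\rangle_G\le C_1(1+\kappa L^{-2})\|u\|^2.
\end{align*}
By minimality, $\kappa\le C_1(1+\kappa L^{-2})$. If $L^2\ge2C_1$, then $\kappa\le\kappa_0:=2C_1$.

\medskip
\emph{Step 4: $s=1$.} Iterating (\ref{eqn_alt}), we obtain for $u:V_{n+m}\to[0,1]$
\begin{equation}\label{eqn_iterate}
E(u|_{V_n})\le\Phi^mE(u)+\frac1n\sum_{j=0}^{m-1}b^{kj\beta}.
\end{equation}
Choose $m$ so that $2b^{-km}$ is smaller than the distance between any two points of $V_n$. For $x\in V_n$, take $w\in W_{km}$ with $x\in f_w(V_n)$. The function $\vphi(A^{km}\cdot-z_w)$ restricts on $V_n$ to the indicator of $x$. So (\ref{eqn_iterate}) gives $E(1_x)\le(\kappa_0+m)b^{km\beta}$. Hence $|E|\le\#V_n(\kappa_0+m)b^{km\beta}$. This bound does not involve $\Theta$, and we take $\Theta$ larger than it. Since $s<1$ would imply $|E|=\Theta$, we have $s=1$.

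\medskip
\emph{Step 5: the bound on $R$.} Let $u\in\R^{V_{n+1}}$. For a piece $T_j$, let $J_j$ be the smallest interval containing the values of $u$ at the ports of its piece cells. Following a path of piece cells shows that
$$\mathrm{length}(J_j)^2\le\frac{RN}{M_0}G(u).$$
For a gate $I$, let $r_I$ be the distance between the intervals of $T_I^0$ and $T_I^1$. If $\tau_I=M_0$, a path through the gate cells gives the same bound for $r_I^2$.

Otherwise $g_I\ge1$ by (\ref{eqn_alt}). Suppose that $r_I>0$. An affine change followed by truncation turns $u$ into a function $v$ with values in $[0,1]$ and $G(v)\le G(u)/r_I^2$, which equals $i$ at the ports of the piece cells of $T_I^i$. The function $(1-\zeta_I^0)v+\zeta_I^1(1-v)$ is admissible for $g_I$. By (\ref{eqn_product}), (c) and (\ref{eqn_small}),
$$1\le8G(v)+4\langle v;\zeta_I^0\rangle_{G_I}+4\langle1-v;\zeta_I^1\rangle_{G_I}\le8G(v)+C\kappa_0L^{-2}(1+RG(v)).$$
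For large $L$, this gives $r_I^2\le C(1+RL^{-2})G(u)$.

The gates connect all the pieces. So the oscillation of $u$ on $\Pi$ is at most the sum of the lengths of the $J_j$ and of the numbers $r_I$. Since $\Tr G\le E$, we conclude that
$$R\le C_2\big(1+RL^{-2}+RN/M_0\big).$$
Take $L$ so large that also $L^2\ge4C_2$. By (\ref{eqn_super}), $C_2N/M_0\le1/4$ for all large $k$. Then $R\le2C_2$, and the proof is complete.
\end{proof}

\section{Weak Monotonicity and Continuous Functions}\label{sec_mono}

From now on $L,k,\delta$ are fixed. Constants may depend on them, but not on $n$ or $m$.

We need an interpolation operator. Let $\vphi$ be a cutoff on $V_n+\Z^d$, where $n$ is an integer or $*$. For $u\in\R^{V_m}$, put
$$I_mu=\frac{\sum_{w\in W_{km}}u(x_w)\vphi(A^{km}\cdot-z_w)}{\sum_{w\in W_{km}}\vphi(A^{km}\cdot-z_w)}.$$
This is a function on $V_{n+m}$, or on $V_*$ if $n=*$. The denominator is at least $1$. On $f_w(V_n)$, only the cells $w'$ touching $w$ contribute. If $E$ is a network with $E(\vphi_z)\le C$ for all $z$, the quotient rule therefore gives
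$$E((I_mu)\circ f_w)\le C\sum_{w'\text{ touching }w}(u(x_w)-u(x_{w'}))^2.$$
Touching cells have a common port and, by Lemma \ref{lem_neighbor}, comparable weights. Hence
\begin{equation}\label{eqn_interp}
\Phi^mE(I_mu)\le Ca_m(u).
\end{equation}
Since $P\subseteq\Pi$ and $M\ge2$, we also have, for $m\ge l$,
\begin{equation}\label{eqn_heavy}
\text{each }x\in V_l\text{ is a port of some }w\in W_{km}\text{ with }\rho_w\ge c_l2^m,
\end{equation}
where $c_l>0$ does not depend on $m$.

\begin{thm}\label{thm_mono}
There are parameters $\tau$ and a cutoff $\vphi$ on $V_*+\Z^d$ such that
$$a_l(u)\le Ca_{l+m}(u),\qquad a_m(\vphi_z)\le C$$
for all $l,m\ge0$, $u\in\R^{V_{l+m}}$ and $z\in\Z^d$.
\end{thm}

\begin{proof}
First use the objects $\tau,E,\vphi$ given by Theorem \ref{thm_fixed} for a fixed $n$. Let $u:V_m\to[0,1]$. By (\ref{eqn_heavy}) and Lemma \ref{lem_neighbor}, $(I_mu(p)-u(p))^2\le Ca_m(u)$ for $p\in P$. Combining this with (\ref{eqn_fixed}), (\ref{eqn_iterate}) and (\ref{eqn_interp}), we find
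$$a_0(u)\le CE(I_mu|_{V_n})+Ca_m(u)\le Ca_m(u)+\frac Cn\sum_{j=0}^{m-1}b^{kj\beta}.$$
Next, $a_m\le CE$ for all $m\le n$, with the constant from (\ref{eqn_fixed}). Indeed, if this holds for $m-1$, then $a_m\le C\Phi E$. Since $V_m\subseteq V_n$, it follows that $a_m\le C\Tr\Phi E\le CE$. In particular, $a_m(\vphi_z)\le C$ for $m\le n$.

Let $n\to\infty$ along a subsequence on which $\tau$ converges and $\vphi$ converges pointwise. For the limit we obtain $a_m(\vphi_z)\le C$ and $a_0\le Ca_m$. Applying $\Phi^l$ to the last inequality finishes the proof.
\end{proof}

Fix these weights, and fix an ultrafilter $\mathcal U$ on $(0,1)$ converging to $1$. For $u:V_*\to\R$ with $\sup_ma_m(u)<\infty$, define
$$\calE(u)=\lim_{\lambda\to\mathcal U}(1-\lambda)\sum_{m=0}^\infty\lambda^ma_m(u).$$
This is a Markovian quadratic form, and it lies between $\varliminf a_m$ and $\varlimsup a_m$. Shifting a bounded sequence does not change this limit. So Theorem \ref{thm_mono} and the identity $\Phi a_m=a_{m+1}$ give
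\begin{equation}\label{eqn_E}
\calE(u)\asymp\sup_ma_m(u),\qquad\calE(u)=\sum_{w\in W_k}\rho_w\calE(u\circ f_w).
\end{equation}
Many weights are smaller than $1$, so continuity is not automatic for functions of finite energy. Let
$$\calF_0=\{u\in C(K):\sup_ma_m(u)<\infty\}.$$

\begin{prop}\label{prop_cont}
$\calF_0$ is uniformly dense in $C(K)$. Moreover, there is a continuous cutoff $\chi$ on $Y$ with $\chi_z|_K\in\calF_0$ for all $z$.
\end{prop}

\begin{proof}
Let $g\in C_c(Y)$. We approximate $g$ uniformly by continuous functions of finite energy. Let $\mathcal H$ be the space of functions on $V_*+\Z^d$ which vanish outside the $2$-neighbourhood of the support of $g$ and satisfy $\sup_ma_m(u_z)<\infty$ for all $z$. Give it the squared norm $\sum_z(\calE(u_z)+u_z(p_0)^2)$. By (\ref{eqn_E}), point evaluations are bounded and $\mathcal H$ is a Hilbert space. So a bounded sequence which converges pointwise converges weakly.

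Define $I_m$ using the cutoff from Theorem \ref{thm_mono} and all cells of $Y$. By Lemma \ref{lem_neighbor}, (\ref{eqn_interp}) still holds after both sides are summed over the translates of $K$. Apply it with $E=a_l$ for all $l$. This gives
$$\sum_z\calE((I_mu)_z)\le C\sum_za_m(u_z).$$
For bounded $u$, let $o_m(u)$ be the largest oscillation of $u$ on the sets $f_w(V_*)+z$ with $w\in W_{km}$. These numbers decrease to a limit $\omega(u)$, and $\omega$ is a seminorm with $\omega(u)\le2\|u\|_\infty$. Points at distance less than $c_0b^{-km}$ lie in touching cells, which have a common port. So $u$ is uniformly continuous if $\omega(u)=0$.

We claim that for bounded $u\in\mathcal H$ supported in a smaller neighbourhood of the support of $g$, there are $u'$ arbitrarily close to $u$ in $\mathcal H$, with arbitrarily small increase of support, such that
\begin{equation}\label{eqn_halve}
\omega(u')\le\omega(u)/2,\qquad\|u'-u\|_\infty\le C\omega(u).
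\end{equation}
We may assume that $\omega(u)>0$. Normalize the functions $(c_0b^{-km}-\dist(\cdot,K_w+z))^+$, with $w\in W_{km}$ and $z\in\Z^d$, to a partition of unity on $Y$. Its members are $Cb^{km}$-Lipschitz. Let $\tilde u_m$ be their linear combination with coefficients $u(x_w+z)$, and put $S_mu=I_{m+j}\tilde u_m$.

On a cell of level $km$, each value of $S_mu$ is a convex combination of the coefficients of cells at most two steps away. Together with the Lipschitz bound and Lemma \ref{lem_neighbor}, this gives
$$\|S_mu-u\|_\infty\le Co_m(u),\qquad\omega(S_mu)\le Cb^{-kj}o_m(u),\qquad\sum_z\calE((S_mu)_z)\le C_j\sum_za_m(u_z),$$
where $C$ does not depend on $j$. By (\ref{eqn_heavy}), it also gives $(S_mu(x)-u(x))^2\le C_x2^{-m}\sum_za_m(u_z)$ for each $x$. Fix $j$ with $Cb^{-kj}\le1/4$. Then $S_mu\to u$ weakly in $\mathcal H$. For large $m$ we have $o_m(u)\le2\omega(u)$, so $S_mu$ satisfies (\ref{eqn_halve}). These two conditions are convex. Mazur's lemma proves the claim.

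Start with $u_0=I_mg$. For large $m$, both $\|u_0-g\|_\infty$ and $\omega(u_0)$ are as small as we like. Apply the claim repeatedly, with summable errors in $\mathcal H$ and a total increase of support less than $1$. The resulting sequence converges in $\mathcal H$ and uniformly. Its limit $u_\infty$ satisfies $\omega(u_\infty)=0$ and $\|u_\infty-u_0\|_\infty\le C\omega(u_0)$. It extends continuously to $Y$.

Restriction to $K$ proves the first assertion. For the second, take $g=1$ on $K$ and $g=0$ on the translates disjoint from $K$. Approximate $g$ within $1/4$, and put $\chi=(0\vee(2u_\infty-\frac12))\wedge1$.
\end{proof}

\section{Proof of Theorem \ref{thm_form}}\label{sec_form}

For $w\in W_{km}$, put $\mu_w=b^{-km\beta}\rho_w$. Then
\begin{equation}\label{eqn_mu}
\mu=\sum_{w\in W_{km}}\mu_w(f_w)_*\mu.
\end{equation}
Let $x\in K_w$. The ball $B(x,c_0b^{-km})$ meets only cells touching $K_w$, and $B(x,2b^{-km})$ contains $K_w$. By Lemma \ref{lem_neighbor}, $\mu(B(x,r))\asymp\mu_w$ whenever $r\asymp b^{-km}$. Thus $\mu$ is doubling.

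Let $u\in\calF_0$. For $w\in W_{km}$, let $w^-$ be its ancestor of level $k(m-1)$. The points $x_w$ and $x_{w^-}$ are ports of children of $w^-$. These $\#W_k$ children form a connected family and have comparable weights. Hence
$$\sum_{w\in W_{km}}\mu_w(u(x_w)-u(x_{w^-}))^2\le Cb^{-km\beta}a_m(u).$$
Sum the square roots over $m$, using Minkowski's inequality on the space of infinite words and the continuity of $u$. We obtain
\begin{equation}\label{eqn_PI}
\int_K(u-u(p))^2\md\mu\le C\calE(u)\qquad(p\in P).
\end{equation}
In particular, if $x$ is a port of $w$, then
$$\Big(u(x)-\int_Ku\circ f_w\,\md\mu\Big)^2\le C\calE(u\circ f_w)\le C\rho_w^{-1}\calE(u).$$
By (\ref{eqn_heavy}), this has the following consequence.

\medskip
$(*)$ If $u_j\in\calF_0$ have bounded energy and converge in $L^2(K;\mu)$ to a continuous function $u$, then $u_j\to u$ pointwise on $V_*$.
\medskip

Suppose that $(u_j)$ is $\calE$-Cauchy and tends to $0$ in $L^2$. By $(*)$ and (\ref{eqn_E}),
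$$a_m(u_j)=\lim_{l\to\infty}a_m(u_j-u_l)\le C\varliminf_{l\to\infty}\calE(u_j-u_l)$$
for all $m$. So $\calE(u_j)\to0$, and $(\calE,\calF_0)$ is closable. The closure $(\calE,\calF)$ of this Markovian form is a Dirichlet form \cite[Theorem 3.1.1]{FOT11}. It is regular by Proposition \ref{prop_cont}. By $(*)$, $\calF\cap C(K)=\calF_0$, which proves (2).

By (\ref{eqn_E}) and (\ref{eqn_mu}), the maps $u\mapsto u\circ f_w$ are bounded both for $\calE$ and in $L^2$. So the self-similarity in (\ref{eqn_E}) extends to $\calF$, which proves (1).

Finally, let $u,v\in\calF$, with $v$ constant on a neighbourhood of the support of $u$. For large $m$ and each $w\in W_{km}$, one of $u\circ f_w$ and $v\circ f_w$ is constant. Iterating (1) gives $\calE(u,v)=0$. Thus the form is strongly local.\qed

\section{Proof of Theorem \ref{thm_hk}}\label{sec_hk}

Let $\Gamma(u)$ denote the energy measure of $u$, normalized to have total mass $\calE(u)$. We use the following result.

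\begin{thm}[{Eriksson-Bique \cite[Theorem 1.1]{EB26}}]\label{thm_EB}
Consider a strongly local regular Dirichlet form on a complete metric space with a doubling Radon measure $\mu$ of full support. It satisfies $\mathrm{HKE}(\beta)$ if and only if the following two conditions hold for all balls $B=B(x,r)$, with $r$ at most twice the diameter.
\begin{enumerate}
\item[(PI)] $\inf_{t\in\R}\int_B(u-t)^2\md\mu\le Cr^\beta\Gamma(u)(B(x,Cr))$ for all $u\in\calF$.
\item[(Cap)] There is a continuous $\psi\in\calF$ with $\psi=1$ on $B$, $\psi=0$ outside $B(x,2r)$, and $\calE(\psi)\le Cr^{-\beta}\mu(B)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_hk}]
It suffices to check (PI) for $u\in\calF_0$. For $r>c_0$ it follows from (\ref{eqn_PI}). Otherwise take the largest $m$ with $r\le c_0b^{-km}$, and take $w\in W_{km}$ with $x\in K_w$. The formula $\int g\,\md\Gamma(u)=\calE(u,ug)-\frac12\calE(u^2,g)$ and self-similarity give
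$$\Gamma(u)=\sum_{w'\in W_{km}}\rho_{w'}(f_{w'})_*\Gamma(u\circ f_{w'}).$$
Only cells touching $w$ meet $B$, and each of them has a port in common with $w$. By (\ref{eqn_mu}), (\ref{eqn_PI}) and Lemma \ref{lem_neighbor},
$$\int_B(u-u(x_w))^2\md\mu\le C\sum_{w'\text{ touching }w}\mu_{w'}\calE(u\circ f_{w'})\le Cr^\beta\Gamma(u)(B(x,Cr)).$$

For (Cap), take the least $m\ge0$ with $2b^{-km}<r$. Let $\chi$ be the cutoff from Proposition \ref{prop_cont}. Let $\psi$ be the maximum of the functions $\chi(A^{km}\cdot-z_w)$ over the boundedly many $w\in W_{km}$ whose cells meet $B$. It is continuous, equals $1$ on $B$ and vanishes outside $B(x,2r)$. By self-similarity and Lemma \ref{lem_neighbor},
$$\calE(\psi)\le C\sum_{K_w\cap B\ne\emptyset}\rho_w\le Cr^{-\beta}\mu(B).$$
Now apply Theorem \ref{thm_EB}.
\end{proof}

\section{Proof of Theorem \ref{thm_sharp}}\label{sec_sharp}

By Theorem \ref{thm_EB}, (PI) and (Cap) hold. Under these conditions and volume doubling, Murugan \cite[Theorem 1.6]{Mur20} proved that for $0<r\le|x-y|$, the points $x$ and $y$ are joined by a chain of at most $C(|x-y|/r)^{\beta/2}$ steps, each shorter than $r$. For $r=c_0b^{-n}$, consecutive points of such a chain lie in touching cells of level $n$. Hence $\Delta_n\le Cb^{n\beta/2}$, that is, $\beta\ge2\theta$.

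Now let $K$ be SC, so that $\theta=1$, and suppose that $\beta=2$. By (Cap), for a maximal $t$-separated set there is a partition of unity $(\psi_y)$ in $\calF\cap C(K)$ with $\psi_y=0$ outside $B(y,2t)$ and $\calE(\psi_y)\le Ct^{-2}\mu(B(y,t))$. For a Lipschitz function $u$, put $u_t=\sum_yu(y)\psi_y$. Strong locality gives
$$\Gamma(u_t)(B(y,t))\le Ct^{-2}\mu(B(y,t))\big(\osc_{B(y,3t)}u\big)^2.$$
Apply (PI) to $u_t$ and let $t\to0$. The reverse Fatou lemma yields
$$\inf_{a\in\R}\int_{B(x,r)}(u-a)^2\md\mu\le Cr^2\int_{B(x,Cr)}(\mathrm{Lip}\,u)^2\md\mu,$$
where $\mathrm{Lip}\,u$ is the pointwise Lipschitz constant. On a complete doubling space, this implies the $2$-Poincar\'e inequality for upper gradients \cite[Theorem 2]{Kei03}. By Cheeger \cite[Section 14]{Che99}, if such a space has a bi-Lipschitz embedding into a Euclidean space, then its tangent cones at almost every point are bi-Lipschitz equivalent to Euclidean spaces. But all tangent cones of SC are Ahlfors regular of dimension $\log8/\log3$, which is not an integer. This contradiction shows that $\beta>2$.\qed

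\end{document}
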